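\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Op}{\mathfrak{Op}}
\newcommand{\Sch}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Ehyp}{\mathcal E_{\rm hyp}}
\newcommand{\Edio}{\mathcal E_{\rm dio}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Magnetic Hamiltonians beyond the Short-Range Regime:\\ Localization and Arnold Tongues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the spectral type of planar magnetic Hamiltonians whose field has a constant sign at infinity and decays like $|x|^{-\alpha}$, $0<\alpha\le 1$. No rotational symmetry is assumed. For $\alpha<1$ the Schr\"odinger operator has no absolutely continuous spectrum, and it has dense pure point spectrum for almost every value of a coupling constant. For the critical fields $B=b(\theta)/|x|$ and an elliptic magnetic pseudodifferential operator, we attach a circle diffeomorphism to each energy with a regular connected Fermi curve. The essential support of the absolutely continuous spectrum is exactly the set of energies at which its rotation number is rational. As a consequence, the dense point spectrum in the critical example of Miller and Simon is unstable. For a generic profile $b$ the absolutely continuous spectrum fills the whole half-line and the eigenvalues are nowhere dense, yet the absolutely continuous spectral measure vanishes on a Cantor set of positive Lebesgue measure.
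\end{abstract}

\section*{Introduction}

A magnetic field that tends to zero at infinity does not move the essential spectrum of a quantum Hamiltonian. Whether it changes the nature of this spectrum depends on the rate of decay. The question makes sense for any kinetic energy $h$, through the gauge covariant quantization
\[
[\Op^A(h)u](x)=(2\pi)^{-n}\iint e^{i(x-y)\cdot\xi}\,e^{-i\int_{[x,y]}A}\,h(\xi)\,u(y)\,dy\,d\xi ,\qquad dA=B .
\]
Iftimie, M\u antoiu and Purice \cite{IMP} developed its symbolic calculus and used it to settle the short-range case. If $B$ and its derivatives are $O(|x|^{-1-\epsilon})$, a limiting absorption principle holds away from the eigenvalues and the critical values of $h$ (\cite[Theorem 7.3]{IMP}). They also point out that this theorem cannot extend to $\epsilon\le0$.

The obstruction is the example of Miller and Simon (\cite{MS}, \cite[Section 6.2]{CFKS}). Consider $(D-A)^2$ in the plane, with a radial field that behaves like $b|x|^{-\alpha}$. For $\alpha<1$ the spectrum is dense pure point. For $\alpha=1$ it is dense pure point in $[0,b^2]$ and absolutely continuous above $b^2$. The proof uses the conservation of angular momentum, and says nothing about a field which is not rotation invariant. Our purpose is to find what happens without the symmetry. The answer is different in the two cases.

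\smallskip\noindent
{\it 1. Slow decay.} For $\alpha<1$ the localization is robust. If $B$ is a symbol of order $-\alpha$, bounded below at infinity by $c|x|^{-\alpha}$, then $H=(D-A)^2+V$ has no absolutely continuous spectrum. If $W>0$ is a Schwartz function, $H+tW$ has dense pure point spectrum for almost every $t$.

\smallskip\noindent
{\it 2. Critical decay.} Let $B=b(\theta)/|x|$ at infinity, with $b>0$. The classical motion is now scale invariant. For a particle with momentum of length $k$ and direction $\psi$, the polar angle $\theta$ of the position obeys
\[
\frac{d\theta}{d\psi}=\frac{k\sin(\theta-\psi)}{b(\theta)} .
\]
One turn of the momentum therefore defines a circle diffeomorphism, with a rotation number $\rho(E)$ depending on the energy $E$. We prove that {\it the set $\{E\mid\rho(E)\in\mathbb Q\}$ is an essential support of the absolutely continuous spectrum}. This holds for every profile $b$, and for every elliptic $h$ at the energies where its level curve is regular and connected.

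For constant $b$, the function $\rho$ increases strictly from $0$ to $1$ and then stays equal to $1$. This gives the single mobility edge of Miller and Simon. For generic $b$, it is a devil's staircase, constant on an interval (an Arnold tongue) for each rational value. The absolutely continuous spectrum then consists of infinitely many bands, which together are dense in the half-line. Between them remains a Cantor set of positive measure on which there are no absolutely continuous states.

\smallskip
The closest earlier work is that of Cornean, Herbst and Skibsted \cite{CHS}. They reduced the classical motion in a field homogeneous of degree $-1$ to a flow on a torus. Above a threshold energy they found an attracting periodic orbit, and they described the quantum dynamics there. Eigenvalues above a threshold are excluded, for general fields of size $O(1/|x|)$, in \cite{AHK}. To our knowledge, the spectral type was not known for non-radial fields below these thresholds, nor for $\alpha<1$.

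Several of our tools come from elsewhere. The construction of a conjugate operator from a Morse--Smale flow at infinity follows the theory of operators of order zero and of internal waves (\cite{CS}, \cite{CdV}, \cite{DZ}). Diophantine rotation numbers were studied in that setting in \cite{CL}. The conservation of the magnetic moment to all orders is classical (\cite{Kr}, \cite{RV}). The averaging over a coupling constant goes back to \cite{SW}, \cite{CH}, and the measure theory of families of circle maps to \cite{Ar}, \cite{He1}, \cite{Ts}. What makes localization accessible here is a comparison of two exponents. At almost every energy, the resolvent of any of our operators loses slightly more than two powers of $|x|$. The Weyl quantization of a classical first integral commutes with $H$ up to an error that gains three. No quantum normal form is needed.

The article is organized as follows. After fixing the notations, we state in Section 1 our hypotheses and the results that we quote. Section 2 turns the above comparison into a criterion for localization. Section 3 applies it to slowly decaying fields (Theorem \ref{slow}). Section 4 deals with the circle maps. In Section 5 we prove the classification at critical decay (Theorem \ref{crit}) and describe the generic spectrum (Theorem \ref{gen}).

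\section*{Notations and conventions}

We work in $\R^2$ and set $\T=\R/2\pi\mathbb Z$, $e(\theta)=(\cos\theta,\sin\theta)$ and $v^\perp=(-v_2,v_1)$. Polar coordinates are written $x=re(\theta)$. We put $D=-i\nabla$ and $\Pi=D-A$, and we denote by $\eta=\xi-A(x)$ the kinetic momentum. Functions on phase space are usually written in the variables $(x,\eta)$, but the Weyl quantization $\Op$ always refers to $(x,\xi)$. The letter $\zeta$ stands for a smooth function of $x$, with values in $[0,1]$, equal to $0$ on a sufficiently large disc and to $1$ near infinity.

$S^\mu$ is the space of functions of $x$ with $|\partial^\gamma a|\le C_\gamma\jp x^{\mu-|\gamma|}$. The space $S^{m,\mu}$ consists of the symbols with
\[
|\partial_x^\gamma\partial_\xi^{\gamma'}a|\le C_{\gamma\gamma'}\jp x^{\mu-|\gamma|}\jp\xi^{m-|\gamma'|},
\]
and $\Psi^{m,\mu}=\Op(S^{m,\mu})$.

$L^2_\sigma$ has the norm $\|u\|_\sigma=\|\jp x^\sigma u\|_{L^2}$, and $\mathcal H_\sigma$ is the Fr\'echet space of all $u$ such that $\Pi^\gamma u\in L^2_\sigma$ for every $\gamma$. The intersection of the spaces $\mathcal H_\sigma$ is the Schwartz space $\Sch$. An operator {\it has weight $\mu$} if it is continuous from $\mathcal H_\sigma$ to $\mathcal H_{\sigma-\mu}$ for every $\sigma$. A family of operators has weight $\mu$ if this continuity is uniform.

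$|\Delta|$ is the Lebesgue measure of $\Delta\subset\R$. We write $\one_\Delta(H)$ for the spectral projections of $H$, and $P_{\rm ac}$ for the projection on its absolutely continuous subspace. A number $\rho$ is {\it Diophantine} if there are $c,N>0$ with $|q\rho-p|\ge cq^{-N}$ for all integers $p$ and $q\ge1$.

\section{Preliminaries}

\subsection{The fields and the Hamiltonians}

The field $B=\partial_1A_2-\partial_2A_1$ and the potential $V$ are real and smooth. We work under one of the following two assumptions.

\begin{hypothesis}[slow decay]\label{I}
For some $\alpha\in(0,1)$ one has $B\in S^{-\alpha}$, and $B(x)\ge c|x|^{-\alpha}$ for large $|x|$, with $c>0$. The Hamiltonian is $H=\Pi^2+V$ with $V\in S^{-2}$. In this case we set $h(\xi)=|\xi|^2$.
\end{hypothesis}

\begin{hypothesis}[critical decay]\label{II}
There is a smooth function $b>0$ on $\T$ such that $B-\zeta\,b(\theta)/r\in S^{-3}$. The function $h(\xi)$ is a real elliptic symbol of order $m>0$, positive at infinity. The Hamiltonian is $H=\Op^A(h)+V$ with $V\in S^{-2}$. In this case we set $\alpha=1$.
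\end{hypothesis}

Both are preserved when a real Schwartz function is added to $V$. By gauge covariance we may take $A(x)=x^\perp\int_0^1sB(sx)\,ds$, whose components belong to $S^{1-\alpha}$. Let $h_A(x,\xi)=h(\xi-A(x))$. In the variables $(x,\eta)$ its Poisson bracket with a function $u$ is
\begin{equation}\label{PB}
\{h_A,u\}=\nabla h(\eta)\cdot\partial_xu-B(x)\,\nabla h(\eta)^\perp\cdot\partial_\eta u .
\end{equation}

\subsection{Symbolic calculus}

For $a\in S^{m,\mu}$ and $a'\in S^{m',\mu'}$, the Weyl calculus (\cite[Section 18.5]{Ho}) gives
\begin{equation}\label{weyl}
\begin{split}
i[\Op(a),\Op(a')]-\Op(\{a,a'\})&\in\Psi^{m+m'-3,\,\mu+\mu'-3},\\
\tfrac12\big(\Op(a)\Op(a')+\Op(a')\Op(a)\big)-\Op(aa')&\in\Psi^{m+m'-2,\,\mu+\mu'-2},
\end{split}
\end{equation}
uniformly on bounded sets of symbols. Under Hypothesis \ref{II} we have $A\in S^0$, so the elements of $\Psi^{m,\mu}$ have weight $\mu$.

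\begin{lemma}\label{symb}
Under Hypothesis \ref{II}, $\Op^A(h)-\Op(h_A)\in\Psi^{m-1,-2}$.
\end{lemma}

\begin{proof}
As in \cite[Section 6.2]{IMP}, the Weyl symbol of $\Op^A(h)$ is the oscillatory integral
\[
(2\pi)^{-2}\iint e^{iy\cdot\xi'}h\big(\xi+\xi'-\Gamma(x,y)\big)\,dy\,d\xi',\qquad \Gamma(x,y)=\int_{-1/2}^{1/2}A(x+sy)\,ds .
\]
If $\Gamma$ is replaced by $A(x)$, the integral equals $h_A$. The term linear in $y$ in the Taylor expansion of $\Gamma$ vanishes. By Peetre's inequality,
\[
|\partial_x^\gamma\partial_y^{\gamma'}(\Gamma(x,y)-A(x))|\le C_{\gamma\gamma'}\jp x^{-2-|\gamma|}\jp y^{4+|\gamma|}.
\]
Write the difference of the two amplitudes by the mean value formula, as a product of $\Gamma-A$ with an average of $\nabla h$. Integrations by parts in $\xi'$ and $y$ absorb the powers of $\jp y$ and $\jp{\xi'}$, and leave a symbol in $S^{m-1,-2}$.
\end{proof}

\begin{lemma}\label{basic}
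Under either hypothesis, $H$ is self-adjoint and bounded from below, and:
\begin{itemize}
\item[a)] $\sigma_{\rm ess}(H)=h(\R^2)$;
\item[b)] if $u\in L^2_\sigma$ and $(H-E)u\in\Sch$, then $u\in\mathcal H_\sigma$;
\item[c)] $\jp x^{-s}\one_I(H)$ is Hilbert--Schmidt for $s>1$ and every bounded interval $I$.
\end{itemize}
\end{lemma}

\begin{proof}
These facts are standard. For self-adjointness and semiboundedness see \cite[Section 5]{IMP}. Under Hypothesis \ref{I}, a) is \cite[Theorem 6.1]{CFKS}. On each disc of radius $2$ there is a gauge in which the coefficients of $H$ and their derivatives are bounded independently of the centre. Summing the interior elliptic estimates gives b). Point c) follows from the diamagnetic bound on the kernel of $e^{-H}$.

Under Hypothesis \ref{II}, $H\in\Psi^{m,0}$ is elliptic in $\xi$, so $H-E$ has an inverse modulo $\Psi^{-\infty,0}$. This gives b). It also shows that $\jp D^N\one_I(H)$ is bounded for all $N$, whence c). Finally, the essential spectrum of such an operator is the set of limit values of its symbol as $|x|\to\infty$.
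\end{proof}

\subsection{Three quoted results}

{\it (A) Consequences of Lemma \ref{basic} c).} Fix $s>1$. For almost every $E$, the operators $\jp x^{-s}(H-E-i\epsilon)^{-1}\jp x^{-s}$ converge in norm as $\epsilon\downarrow0$ (\cite[Section 6.1]{Ya}). Moreover, the spectral measure of $H$ is carried by the energies $E$ for which $(H-E)u=0$ has a non-zero solution in $L^2_{-s}$ (\cite{PSW}).

\smallskip\noindent
{\it (B) Mourre's theorem} (\cite{Mo}, \cite[Chapter 7]{ABG}). Let $H$ be semibounded and of class $C^2$ with respect to a self-adjoint operator $\mathcal A$. Assume that
\begin{equation}\label{mourre}
\one_I(H)\,i[H,\mathcal A]\,\one_I(H)\ge c\,\one_I(H)+K
\end{equation}
for an open interval $I$, some $c>0$ and a compact $K$. Then the eigenvalues in $I$ have finite multiplicity and do not accumulate in $I$. Near every other point of $I$, an estimate (\ref{mourre}) holds with $K=0$. If $K=0$ and $s>1/2$, the function $\jp{\mathcal A}^{-s}(H-z)^{-1}\jp{\mathcal A}^{-s}$ extends norm continuously to $I$ from each half-plane.

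\smallskip\noindent
{\it (C) The Herman--Yoccoz theorem} (\cite{He2}, \cite{Yo}). An orientation preserving $C^\infty$ diffeomorphism of $\T$ with Diophantine rotation number is $C^\infty$ conjugate to a rotation.

\section{Confining energies}

In this section either hypothesis may hold. The following definition asks for operators of the size of $\jp x^\lambda$ which almost commute with $H$ at energy $E$. The parameter $\nu$ serves only to regularize them.

\begin{definition}\label{conf}
A real number $E$ is {\rm confining} if there is $\delta>0$ such that, for every $\lambda\in\R$, one can find operators $T_\nu$, $T'_\nu$ ($0\le\nu\le1$) with the following properties.
\begin{itemize}
\item[i)] The families $T_\nu$, $T_\nu'$ have weight $\lambda$, and the family
\[
S_\nu:=(H-E)T_\nu-T'_\nu(H-E)
\]
has weight $\lambda-3$.
\item[ii)] Each $T_\nu$ with $\nu>0$ has weight $\lambda-3$, and $T_\nu u\to T_0u$ in the sense of distributions as $\nu\to0$, for all $u\in\mathcal H_\sigma$ and all $\sigma$.
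\item[iii)] There is an operator $G$, mapping $L^2_\sigma$ into $L^2_{\sigma+\lambda}$ for all $\sigma$, such that $GT_0-1$ has weight $-\delta$.
\end{itemize}
\end{definition}

\subsection{Decay of solutions}

Let $s=5/4$, and let $\mathcal N$ be a Borel null set outside which the limit in (A) exists.

\begin{proposition}\label{decay}
Let $E\notin\mathcal N$ be confining. If $u\in L^2_\sigma$ for some $\sigma\in\R$ and $(H-E)u\in\Sch$, then $u\in\Sch$. Moreover, $H-E$ is a bijection of $\Sch$.
\end{proposition}

\begin{proof}
For $w\in\mathcal H_s$ write $w=(H-E-i\epsilon)^{-1}\big((H-E)w-i\epsilon w\big)$ and let $\epsilon\downarrow0$. Since $E\notin\mathcal N$, we get
\begin{equation}\label{apriori}
\|w\|_{-s}\le C_E\|(H-E)w\|_s,\qquad w\in\mathcal H_s .
\end{equation}

Let $u$ be as in the statement. By Lemma \ref{basic} b), $u\in\mathcal H_\sigma$. Take $\lambda=\sigma+3-s$. For $\nu>0$ we have $T_\nu u\in\mathcal H_s$ by ii). By i),
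\[
(H-E)T_\nu u=T'_\nu(H-E)u+S_\nu u
\]
is bounded in $L^2_s$, uniformly in $\nu$. Hence $T_\nu u$ is bounded in $L^2_{-s}$ by (\ref{apriori}), and $T_0u\in L^2_{-s}$. Since $\lambda-s=\sigma+1/2$, property iii) gives
\[
u=GT_0u-(GT_0-1)u\in L^2_{\sigma+1/2}+L^2_{\sigma+\delta}.
\]
We have gained $\min(1/2,\delta)$ in the exponent. By iteration $u$ belongs to every $\mathcal H_\sigma$, so $u\in\Sch$.

Injectivity on $\Sch$ follows from (\ref{apriori}). If $f\in\Sch$, then $u=(H-E-i0)^{-1}f$ belongs to $L^2_{-s}$ and solves $(H-E)u=f$, so $u\in\Sch$.
\end{proof}

\subsection{Spectral consequences}

From now on $W\in\Sch$ is a strictly positive function and $H_t=H+tW$. We include a proof of the usual averaging formula.

\begin{lemma}\label{aver}
For every $\phi\in L^2$ and every Borel set $\Delta$,
\[
\int_\R\|\one_\Delta(H_t)W^{1/2}\phi\|^2\,dt=|\Delta|\,\|\phi\|^2 .
\]
In particular, if $|\Delta|=0$, then $\one_\Delta(H_t)=0$ for almost every $t$.
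\end{lemma}

\begin{proof}
Fix $z$ with $\im z>0$ and put $K=W^{1/2}(H-z)^{-1}W^{1/2}$. The function
\[
F(t)=\big(\phi,W^{1/2}(H_t-z)^{-1}W^{1/2}\phi\big)=\big(\phi,K(1+tK)^{-1}\phi\big)
\]
is holomorphic, with $\im F\ge0$, for $\im t<\im z/\|W\|_\infty$. Since $-iK$ is accretive and injective, $(1-iyK)^{-1}\to0$ strongly as $y\to+\infty$. Thus $-iyF(-iy)\to\|\phi\|^2$, and the Herglotz representation gives $\int_\R\im F(t)\,dt=\pi\|\phi\|^2$. The two measures in the statement therefore have the same Poisson integral. For the last assertion, use a countable dense set of vectors $\phi$ and the density of the range of $W^{1/2}$.
\end{proof}

\begin{proposition}\label{loc}
Let $\mathcal G$ be a Borel set of confining energies, disjoint from $\mathcal N$.
\begin{itemize}
\item[a)] $\one_{\mathcal G}(H)=0$.
\item[b)] For every $t$, the spectrum of $H_t$ in $\mathcal G$ is pure point, with eigenfunctions in $\Sch$.
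\item[c)] If $\Delta\subset\mathcal G$ has positive measure, then $H_t$ has an eigenvalue in $\Delta$ for a set of $t$ of positive measure.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E\in\mathcal G$, and let $u\in L^2_{-s}$ solve $(H_t-E)u=0$. Lemma \ref{basic} b), applied to $H_t$, gives $u\in\mathcal H_{-s}$. Hence $(H-E)u=-tWu\in\Sch$, and $u\in\Sch$ by Proposition \ref{decay}. If $t=0$, the same proposition gives $u=0$. Now apply the second part of (A) to $H_t$. For $t=0$ it proves a). For general $t$ it shows that the spectral measure in $\mathcal G$ is carried by the countable set of eigenvalues, which proves b). Point c) follows from b) and Lemma \ref{aver}.
\end{proof}

\section{Slowly decaying fields}

Hypothesis \ref{I} is assumed throughout this section.

\begin{theorem}\label{slow}
The operator $H=(D-A)^2+V$ has the following properties.
\begin{itemize}
\item[a)] $\sigma_{\rm ess}(H)=[0,\infty)$, and $H$ has no absolutely continuous spectrum.
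\item[b)] For almost every $E$, $H-E$ is a bijection of $\Sch$.
\item[c)] For almost every $t$, the operator $H+tW$ has an orthonormal basis of eigenfunctions in $\Sch$, and its eigenvalues are dense in $[0,\infty)$.
\end{itemize}
\end{theorem}

The proof needs a classical first integral and a rule for quantizing it. We write $\partial_\psi=\eta^\perp\cdot\partial_\eta$ and
\[
X=\eta\cdot\partial_x-B\,\partial_\psi ,
\]
so that $\{h_A,u\}=2Xu$ by (\ref{PB}). Let $\mathcal P^\mu$ be the space of polynomials in $\eta$ whose terms of degree $j$ have coefficients in $S^{\mu-j(1-\alpha)}$.

\subsection{The magnetic moment}

\begin{lemma}\label{moment}
In the region where $B\ge c|x|^{-\alpha}$ there is a formal series $M=B^{-1}+\sum_{j\ge1}M_j$ with $XM=0$. Here $M_j\in\mathcal P^\alpha$ is real and homogeneous of degree $j$ in $\eta$.
\end{lemma}

\begin{proof}
Regard $\eta$ as a parameter, and use the Lie bracket
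\[
[u,v]=B^{-1}(\partial_1u\,\partial_2v-\partial_2u\,\partial_1v),
\]
the Poisson bracket of the area form $B\,dx_1\wedge dx_2$. The operator $\partial_\psi$ is a derivation of this bracket. With $\ell=\eta_1x_2-\eta_2x_1$ one has
\[
X=-B(\partial_\psi+\ad\ell).
\]

Put $z=x_1+ix_2$ and $\omega=\eta_1+i\eta_2$. Let $\mathfrak g_j$ be the span of the iterated brackets of $j$ factors equal to $\bar\omega z$ or $\omega\bar z$; note that $\ell\in\mathfrak g_1$. Such a bracket has the form $\bar\omega^l\omega^{j-l}u(x)$. Taking a bracket lowers the sum of the orders by $2-\alpha$, so
\[
u\in S^{j-(j-1)(2-\alpha)}=S^{\alpha-(j-2)(1-\alpha)}.
\]
For $j\ge2$ the bracket vanishes if $l=0$ or $l=j$. Hence every element of $\mathfrak g_j$, $j\ge2$, is $|\eta|^2$ times an element of $\mathcal P^\alpha$ of degree $j-2$. Each bracket is also an eigenvector of $\partial_\psi$, so $\mathfrak g_j$ is the direct sum of the kernel and the range of $\partial_\psi$.

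Let $K\in\prod_j\mathfrak g_j$ and $Y\in\mathfrak g_j$. Conjugation by $e^{\ad Y}$ transforms $\partial_\psi+\ad K$ into $\partial_\psi+\ad K'$, with
\[
K'=e^{\ad Y}K-\partial_\psi Y-\tfrac12[Y,\partial_\psi Y]-\dots=K-\partial_\psi Y+\text{terms of degree}>j .
\]
Starting from $K=\ell$, we can thus remove, degree by degree, the components lying in the range of $\partial_\psi$. The first step uses $Y=\eta\cdot x$, for which $\partial_\psi Y=\ell$. It produces the term $\frac12[Y,\ell]=|\eta|^2/2B$, which is in the kernel of $\partial_\psi$. We obtain a formal automorphism $U$ with
\[
U(\partial_\psi+\ad\ell)U^{-1}=\partial_\psi+\ad K,\qquad\partial_\psi K=0,\qquad K=\frac{|\eta|^2}{2B}+\dots
\]
Since $(\partial_\psi+\ad K)K=0$, the series $J=U^{-1}K\in\prod_{j\ge2}\mathfrak g_j$ satisfies $XJ=0$, and it has the same leading term as $K$. Because $X|\eta|^2=0$, we may take $M=2\operatorname{Re}J/|\eta|^2$.
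\end{proof}

\subsection{Quantization}

\begin{lemma}\label{poly}
The following statements hold uniformly on bounded sets of polynomials of a fixed degree.
\begin{itemize}
\item[a)] If $f$ is a polynomial in $\eta$ with coefficients in $S^\mu$, then $\Op(f)$ has weight $\mu$.
\item[b)] If $w\in\mathcal P^\lambda$, then $i[H,\Op(w)]-2\Op(Xw)$ has weight $\lambda-3$.
\end{itemize}
\end{lemma}

\begin{proof}
a) All the derivatives of $A$ of positive order belong to $S^0$. By the Weyl product formula, $\Pi_j\Op(f)-\Op(\eta_jf)=\Op(f_1)$, where $f_1$ has coefficients in $S^\mu$ and $\deg f_1\le\deg f$. By induction on the degree, $\Op(f)=\sum c_\gamma\Pi^\gamma$ with $c_\gamma\in S^\mu$.

b) Since $A\in S^{1-\alpha}$, the class $\mathcal P^\mu$ is unchanged if it is defined with $\xi$ in place of $\eta$. A derivative in $x$ lowers $\mu$ by $1$, and a derivative in $\xi$ lowers it by $1-\alpha$. For polynomials the Weyl product is a finite sum, and its term of order $n$ contains $n$ derivatives of each kind. Only odd orders occur in a commutator. As $h_A\in\mathcal P^{2-2\alpha}$, the symbol of $i[\Pi^2,\Op(w)]-2\Op(Xw)$ belongs to
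\[
\mathcal P^{2-2\alpha+\lambda-3(2-\alpha)}=\mathcal P^{\lambda+\alpha-4}\subset\mathcal P^{\lambda-3}.
\]
The symbol of $[V,\Op(w)]$ belongs to $\mathcal P^{\lambda-2-(2-\alpha)}$, the same class. We conclude by a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}]
We show that every $E$ is confining. Given $\lambda$, let $F_\nu(y)=y^{\lambda/\alpha}(1+\nu y)^{-3/\alpha}$, $y>0$. Then $|F_\nu^{(n)}(y)|\le C_ny^{\lambda/\alpha-n}$ uniformly in $\nu\in[0,1]$. Define a formal series by
\[
F_\nu(M)=\sum_{n\ge0}\frac1{n!}F_\nu^{(n)}(B^{-1})(M-B^{-1})^n=\sum_{j\ge0}w_{\nu,j},
\]
where $w_{\nu,j}$ is homogeneous of degree $j$ in $\eta$. The polynomials $\zeta w_{\nu,j}$ are bounded in $\mathcal P^\lambda$ as $\nu$ varies, and for $\nu>0$ they belong to $\mathcal P^{\lambda-3}$.

Since $X$ is a derivation, $XF_\nu(M)=0$; that is, $\partial_\psi w_{\nu,0}=0$ and $B\partial_\psi w_{\nu,j+1}=\eta\cdot\partial_xw_{\nu,j}$. Choose $N$ with $N(1-\alpha)\ge2$ and set
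\[
w_\nu=\zeta\sum_{j\le N}w_{\nu,j},\qquad T_\nu=T'_\nu=\Op(w_\nu).
\]
Up to terms compactly supported in $x$, we have $Xw_\nu=\zeta\,\eta\cdot\partial_xw_{\nu,N}$. The coefficients of this polynomial are bounded in $S^{\lambda-1-N(1-\alpha)}\subset S^{\lambda-3}$. Lemma \ref{poly} now gives i) and ii) of Definition \ref{conf}. Moreover, $T_0-\zeta B^{-\lambda/\alpha}$ has weight $\lambda-(1-\alpha)$. So iii) holds with $G=\zeta B^{\lambda/\alpha}$ and $\delta=1-\alpha$.

Take $\mathcal G=\R\setminus\mathcal N$. Point a) follows from Lemma \ref{basic} and Proposition \ref{loc} a), and point b) from Proposition \ref{decay}. By Lemma \ref{aver}, $\one_{\mathcal N}(H_t)=0$ for almost every $t$. Point c) then follows from Proposition \ref{loc} b) and Lemma \ref{basic} a).
\end{proof}

\begin{remark}
Some lower bound on $B$ is necessary. If $B$ vanishes in a sector, free wave packets escape inside it, and $H$ has absolutely continuous spectrum.
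\end{remark}

\section{The circle maps of a critical field}

From now on Hypothesis \ref{II} is assumed. We fix an open interval $\mathcal I\subset h(\R^2)$ which contains no critical value of $h$, and such that each level set $\{h=E\}$, $E\in\mathcal I$, is connected.

\subsection{The reduced flow}

The level sets are closed curves. Choose a diffeomorphism $(\psi,E)\mapsto\eta(\psi,E)$ of $\T\times\mathcal I$ onto $h^{-1}(\mathcal I)$ such that $h(\eta(\psi,E))=E$ and
\[
\partial_\psi\eta=n^\perp,\qquad n=\kappa\,\nabla h(\eta),\qquad\kappa=\kappa(\psi,E)>0 .
\]
For the field $b(\theta)/r$, the Hamiltonian vector field (\ref{PB}) is $\kappa^{-1}(n\cdot\partial_x-br^{-1}\partial_\psi)$. We use $\psi$ as the independent variable along its orbits, and denote $d/d\psi$ by a prime. With $e=e(\theta)$, the equations of motion are
\begin{equation}\label{ode}
\theta'=-\frac{n\cdot e^\perp}{b(\theta)},\qquad\frac{r'}r=-\frac{n\cdot e}{b(\theta)} .
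\end{equation}
The first one defines a flow on the torus of the variables $(\theta,\psi)$. For $g\in C^\infty(\T^2)$ we have $(rg)'=r\,\mathcal L_Eg$, where
\[
\mathcal L_E=\partial_\psi-\frac{n\cdot e^\perp}b\,\partial_\theta-\frac{n\cdot e}b .
\]
Equivalently, on the level set $\{h=E\}$,
\begin{equation}\label{bracket}
\Big(\nabla h\cdot\partial_x-\frac br\,\nabla h^\perp\cdot\partial_\eta\Big)(rg)=-\frac b\kappa\,\mathcal L_Eg .
\end{equation}
Differentiating the first equation in (\ref{ode}) with respect to $\theta_0=\theta(0)$ shows that
\begin{equation}\label{liou}
r\,b(\theta)\,\frac{\partial\theta}{\partial\theta_0}\quad\text{is constant along each solution.}
\end{equation}
Thus the particle moves away from the origin exactly when nearby angles are drawn together.

\begin{definition}
Let $f_E:\theta(0)\mapsto\theta(2\pi)$. It is the lift to $\R$ of a circle diffeomorphism, with rotation number $\rho(E)=\lim_jf_E^j(\theta)/2\pi j$. We denote by $\Ehyp$ the set of $E\in\mathcal I$ such that $\rho(E)$ is rational and no periodic orbit of $f_E$ has multiplier $1$. We denote by $\Edio$ the set of $E\in\mathcal I$ such that $\rho(E)$ is Diophantine.
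\end{definition}

The function $\rho$ is continuous. The set $\Ehyp$ is open, because simple zeros of $f_E^q-{\rm id}-2\pi p$ are stable.

\subsection{Almost every energy is hyperbolic or Diophantine}

The maps $f_E$ need not increase with $E$, but they do so in a suitable coordinate.

\begin{lemma}\label{mono}
There is a smooth family of lifts of circle diffeomorphisms $\phi_E$ such that $\tilde f_E=\phi_E^{-1}\circ f_E\circ\phi_E$ satisfies $\partial_E\tilde f_E>0$.
\end{lemma}

\begin{proof}
Define $\phi_E$ by the equation $\partial_E\phi_E=\partial_E\eta(0,E)\cdot e(\phi_E)/b(\phi_E)$, starting from the identity at some energy. Let $\theta$ be the solution of (\ref{ode}) with $\theta(0)=\phi_E(u)$, and put
\[
y=b(\theta)\,\partial_E\theta-\partial_E\eta\cdot e .
\]
Then $y(0)=0$. If $\Theta$ is a primitive of $b$, the first equation in (\ref{ode}) reads $\Theta(\theta)'=\partial_\psi\eta\cdot e$. Differentiating it in $E$, we get
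\[
(b\,\partial_E\theta)'=\partial_\psi\partial_E\eta\cdot e+(n\cdot e)\,\partial_E\theta .
\]
Therefore
\[
b\,y'=(n\cdot e)(y+\partial_E\eta\cdot e)+(n\cdot e^\perp)(\partial_E\eta\cdot e^\perp)=(n\cdot e)\,y+n\cdot\partial_E\eta .
\]
Since $n\cdot\partial_E\eta=\kappa>0$, it follows that $y(2\pi)>0$. Differentiating the identity $\theta(2\pi)=\phi_E(\tilde f_E(u))$ in $E$ gives $y(2\pi)=b(\theta(2\pi))\,(\partial_u\phi_E)(\tilde f_E(u))\,\partial_E\tilde f_E(u)$, and the claim follows.
\end{proof}

Let $d^-_{p,q}(E)$ and $d^+_{p,q}(E)$ be the minimum and the maximum of $\tilde f_E^q-{\rm id}-2\pi p$. The elementary properties of the rotation number give
\begin{equation}\label{rot}
d^-_{p,q}\le2\pi(q\rho-p)\le d^+_{p,q},\qquad\rho=\frac pq\iff d^-_{p,q}\le0\le d^+_{p,q}.
\end{equation}
All the terms in the chain rule for $\partial_E\tilde f_E^q$ are positive, and one of them is a value of $\partial_E\tilde f_E$. So, on a compact interval $J\subset\mathcal I$, the functions $d^\pm_{p,q}$ increase with slope at least $c_J>0$, independently of $p$ and $q$.

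\begin{proposition}\label{meas}
\begin{itemize}
\item[a)] $\rho$ is non-decreasing, and takes each irrational value at most once.
\item[b)] $\mathcal I\setminus(\Ehyp\cup\Edio)$ has measure zero.
\item[c)] If $\rho$ is not constant on an interval $J\subset\mathcal I$, then $|J\cap\Edio|>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $J$ be compact. If $0<q\rho-p\le\epsilon$, then $0<d^-_{p,q}\le2\pi\epsilon$ by (\ref{rot}). In the same way, $-\epsilon\le q\rho-p<0$ implies $-2\pi\epsilon\le d^+_{p,q}<0$. Hence
\begin{equation}\label{small}
\big|\{E\in J\mid0<|q\rho(E)-p|\le\epsilon\}\big|\le4\pi\epsilon/c_J .
\end{equation}

a) Monotonicity follows from Lemma \ref{mono}. By (\ref{small}) and Dirichlet's approximation theorem, the level set of an irrational value has measure zero. Being an interval, it has at most one point.

b) Take $\epsilon=q^{-3}$ in (\ref{small}). For each $q$ only $O(q)$ values of $p$ contribute. By the Borel--Cantelli lemma, almost every $E$ with irrational $\rho(E)$ belongs to $\Edio$.

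Now fix $p/q$. As $\partial_E\tilde f_E^q>0$, the solutions of $\tilde f^q_E(u)=u+2\pi p$ form the graph of a smooth function $E=E(u)$ on an open subset of $\R$. The multiplier at $u$ equals $1$ exactly when $u$ is a critical point of this function. By Sard's theorem, almost every $E$ with $\rho(E)=p/q$ belongs to $\Ehyp$.

c) We follow Herman \cite{He1}, and we may take $J$ compact. Let $E\in J\cap\Edio$. In the smooth coordinate given by (C), $f_E$ is a translation, and $f_{E'}$ differs from it by $O(|E'-E|)$. Thus $|\rho(E')-\rho(E)|\le C_E|E'-E|$ for $E'\in J$. So $J\cap\Edio$ is a countable union of sets on which $\rho$ is Lipschitz. Its image, the set of Diophantine numbers in $\rho(J)$, has positive measure. Hence $J\cap\Edio$ is not a null set.
\end{proof}

\subsection{Escape functions and first integrals}

\begin{lemma}\label{gfun}
\begin{itemize}
\item[a)] If $E\in\Ehyp$, there is a real $g\in C^\infty(\T^2)$ with $\mathcal L_Eg<0$.
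\item[b)] If $E\in\Edio$, there is $g\in C^\infty(\T^2)$ with $g>0$ and $\mathcal L_Eg=0$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $R_\tau(\theta,\psi)=r(\psi+\tau)/r(\psi)$, computed along the solution through $(\theta,\psi)$. Then $\partial_\tau R_\tau=\mathcal L_ER_\tau$. So
\[
g=\int_0^L(R_{-\tau}-R_\tau)\,d\tau\qquad\text{satisfies}\qquad\mathcal L_Eg=2-R_L-R_{-L}.
\]
It remains to find $L$ such that $R_L+R_{-L}>2$ everywhere.

Let $\rho(E)=p/q$, and let $F$ be the map of $\T$ induced by $f_E^q$. It has finitely many fixed points, each attracting or repelling. Choose $\beta<1$ and open neighbourhoods $U_+$ of the attracting points and $U_-$ of the repelling ones, such that $F^{\pm1}(U_\pm)\subset U_\pm$ and $\partial_\theta F^{\pm1}\le\beta$ on $U_\pm$. By compactness, $F^{j_0}(\T\setminus U_-)\subset U_+$ for some $j_0$. Consequently,
\[
\min\big(\partial_\theta F^j,\ \partial_\theta F^{-j}\big)\le C\beta^j\quad\text{on }\T .
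\]
By (\ref{liou}), $R_L+R_{-L}\ge c\beta^{-j}$ for $L=2\pi qj$ and $\psi=0$. Moving the base point along its orbit through a $\psi$-interval of length at most $2\pi$ changes $R_{\pm L}$ by a bounded factor. So it suffices to take $j$ large.

b) By (C) there is a lift $\Phi$ of a smooth diffeomorphism with $\Phi\circ f_E=\Phi+2\pi\rho(E)$. Put $v(\theta,\psi)=\Phi(\theta_0)+\rho(E)\psi$, where $\theta_0$ is the initial value of the solution through $(\theta,\psi)$. Replacing $\psi$ by $\psi+2\pi$ replaces $\theta_0$ by $f_E^{-1}(\theta_0)$ and leaves $v$ unchanged. Hence $\partial_\theta v$ is a smooth positive function on $\T^2$. The product $\partial_\theta v\cdot\partial\theta/\partial\theta_0$ is constant along solutions. By (\ref{liou}), so is $rb/\partial_\theta v$. We take $g=b/\partial_\theta v$.
\end{proof}

\subsection{Opening the tongues}

In this subsection $h$ is {\it radial}. By this we mean that $h(\xi)=h_0(|\xi|)$, with $dh_0/dk>0$ for $k>0$. We take $\mathcal I=(h(0),\infty)$, $E=h_0(k)$ and $\eta=n=ke(\psi)$. With $\varphi=\theta-\psi$, the equations (\ref{ode}) become
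\begin{equation}\label{oderad}
\theta'=\frac{k\sin\varphi}{b(\theta)},\qquad\varphi'=\theta'-1,\qquad\frac{r'}r=-\frac{k\cos\varphi}{b(\theta)} .
\end{equation}
Since $|\theta'|\le k/\min b$, we have $\rho\to0$ as $k\to0$. For $k>\max b$ the interval $\pi/2\le\varphi\le\pi$ is forward invariant, so $\rho=1$. Thus $\rho$ takes its values in $[0,1]$, and it takes every value in $(0,1)$.

\begin{proposition}\label{tongues}
There is a dense $G_\delta$ subset $\mathcal B$ of $C^\infty(\T;(0,\infty))$ such that, for $b\in\mathcal B$, the interval $\{E\mid\rho(E)=p/q\}$ has positive length for every rational $p/q\in(0,1)$.
\end{proposition}

\begin{proof}
Fix $p/q$ in lowest terms. Let $\mathcal U$ be the set of profiles for which $f_E^q-{\rm id}-2\pi p$ takes both signs at some energy $E$. This set is open, and for $b\in\mathcal U$ we have $\rho=p/q$ near such an energy. By Baire's theorem it suffices to show that $\mathcal U$ is dense.

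Let $b\notin\mathcal U$, and choose $E$ with $\rho(E)=p/q$. If $d^-_{p,q}(E)<d^+_{p,q}(E)$, then (\ref{rot}) and strict monotonicity give $d^-_{p,q}<0<d^+_{p,q}$ at some nearby energy, which is excluded. So $f_E^q={\rm id}+2\pi p$. Every orbit on $\T^2$ is then a simple closed curve of period $2\pi q$. By (\ref{liou}), $r$ has the same period.

Replace $b$ by $b+\epsilon\beta$, and let $\vartheta=\partial_\epsilon\theta|_{\epsilon=0}$, the initial value $\theta_0$ being fixed. The variational equation and (\ref{liou}) give $(rb\vartheta)'=-r\beta(\theta)\theta'$. Hence $\partial_\epsilon f^q_E(\theta_0)$ is a negative multiple of
\[
\Lambda_{\theta_0}(\beta)=\int_0^{2\pi q}r\,\beta(\theta)\,\theta'\,d\psi .
\]
If $\Lambda_{\theta_0}$ and $\Lambda_{\theta_1}$ are linearly independent, they have opposite signs on some $\beta$, and then $b+\epsilon\beta\in\mathcal U$ for small $\epsilon>0$. We shall find such a pair by comparing singular supports.

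Let $Z(\theta_0)\subset\T$ be the set of critical values of $\theta$ along the orbit. Outside this set, $\Lambda_{\theta_0}$ has the smooth density $\sum r\operatorname{sgn}\theta'$, the sum being taken over the points of the orbit with a given angle. The critical points are those where $\varphi\equiv0$ or $\pi$ modulo $2\pi$. They exist, because $\varphi$ decreases by $2\pi(q-p)$ over a period. At these points (\ref{oderad}) gives
\[
\theta''=r'/r=\mp k/b\ne0 ,
\]
with the upper sign for $\varphi\equiv0$. So $Z(\theta_0)$ is finite and non-empty.

Above a given $\theta_*\in Z(\theta_0)$ there is at most one critical point of each kind, as each kind determines a single point of $\T^2$. A point of the first kind is a non-degenerate maximum of $\theta$. Since $r'\ne0$, it contributes
\[
c\,(\theta_*-\theta)_+^{1/2}+O(|\theta-\theta_*|),\qquad c\ne0,
\]
to the density. A point of the second kind contributes a similar term with $(\theta-\theta_*)_+^{1/2}$. These two singularities cannot cancel. Hence the singular support of $\Lambda_{\theta_0}$ is exactly $Z(\theta_0)$.

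Finally choose $\theta_*\notin Z(\theta_0)$, and let $\theta_1$ be an initial value of the orbit through $\theta=\psi=\theta_*$. Then $\theta_*\in Z(\theta_1)$. The two functionals have different non-empty singular supports, so they are independent.
\end{proof}

\section{The spectrum at critical decay}

We keep Hypothesis \ref{II} and the interval $\mathcal I$ of Section 4. The sets $\Ehyp$ and $\Edio$ depend only on $h$ and $b$. By Proposition \ref{meas} they cover $\mathcal I$ up to a null set.

\begin{theorem}\label{crit}
The operator $H=\Op^A(h)+V$ has the following properties.
\begin{itemize}
\item[a)] {\rm (Limiting absorption principle)} The eigenvalues in $\Ehyp$ have finite multiplicity and do not accumulate in $\Ehyp$, and this set carries no singular continuous spectrum. For $s>1/2$, the function $\jp x^{-s}(H-z)^{-1}\jp x^{-s}$ extends norm continuously from each half-plane to $\Ehyp\setminus\sigma_{\rm p}(H)$.
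\item[b)] For almost every $E\in\Edio$, $H-E$ is a bijection of $\Sch$.
\item[c)] {\rm (Essential support)} For every Borel set $\Delta\subset\mathcal I$,
\[
\one_\Delta(H)P_{\rm ac}\ne0\iff\big|\{E\in\Delta\mid\rho(E)\in\mathbb Q\}\big|>0 .
\]
\item[d)] For almost every $t$, the spectrum of $H+tW$ in $\mathcal I\setminus\Ehyp$ is pure point, with eigenfunctions in $\Sch$. Every Borel set $\Delta\subset\Edio$ of positive measure contains an eigenvalue of $H+tW$ for a set of $t$ of positive measure.
\end{itemize}
\end{theorem}

We prove three lemmas first. In the first two, $\chi\in C_0^\infty(\mathcal I)$ takes values in $[0,1]$ and equals $1$ near the energy $E$ under consideration. A function $g(\theta,\psi)$ is regarded as a function of $\theta$ and of $\eta\in h^{-1}(\mathcal I)$.

\begin{lemma}\label{dio}
Every $E\in\Edio$ is confining.
\end{lemma}

\begin{proof}
Take $g$ from Lemma \ref{gfun} b), and set
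\[
\tilde g=\chi(h(\eta))\,g+1-\chi(h(\eta)),\qquad a=\zeta\,r\tilde g+1-\zeta .
\]
Then $a\in S^{0,1}$ and $a\ge c\jp x$. By (\ref{PB}) and Hypothesis \ref{II}, $\{h_A,a\}=\zeta j$ modulo $S^{m-1,-2}$, where
\[
j=\Big(\nabla h\cdot\partial_x-\frac br\,\nabla h^\perp\cdot\partial_\eta\Big)(r\tilde g).
\]
The function $j$ depends only on $(\theta,\eta)$ and is a symbol of order $m-1$ in $\eta$. By (\ref{bracket}) it vanishes where $h(\eta)=E$. Since $E$ is a regular value and $h$ is elliptic, $a_1=\zeta j/(h_A-E)$ belongs to $S^{-1,0}$.

Given $\lambda$, let $F_\nu(y)=y^\lambda(1+\nu y)^{-3}$, and put
\[
w_\nu=F_\nu(a),\qquad v_\nu=F_\nu^{(1)}(a)\,a_1 .
\]
These symbols are bounded in $S^{0,\lambda}$ and $S^{-1,\lambda-1}$ respectively. The difference $\{h_A,w_\nu\}-(h_A-E)v_\nu$ is bounded in $S^{m-1,\lambda-3}$. By Lemma \ref{symb}, $H-\Op(h_A)\in\Psi^{m,-2}$. Therefore (\ref{weyl}) shows that
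\[
i[H,\Op(w_\nu)]-\tfrac12\big((H-E)\Op(v_\nu)+\Op(v_\nu)(H-E)\big)
\]
is bounded in $\Psi^{m-1,\lambda-3}$. This is property i) of Definition \ref{conf} for
\[
T_\nu=\Op\big(w_\nu+\tfrac i2v_\nu\big),\qquad T'_\nu=\Op\big(w_\nu-\tfrac i2v_\nu\big).
\]
For $\nu>0$ we have $T_\nu\in\Psi^{0,\lambda-3}$, and the symbols converge locally uniformly as $\nu\to0$; this gives ii). With $G=\Op(a^{-\lambda})$ we have $GT_0-1\in\Psi^{-1,-1}$, which gives iii).
\end{proof}

\begin{lemma}\label{hyp}
Let $E\in\Ehyp$. There is a self-adjoint operator $\mathcal A\in\Psi^{-\infty,1}$ such that $H$ is of class $C^2(\mathcal A)$, the commutator $[H,\mathcal A]$ is bounded, and (\ref{mourre}) holds on a neighbourhood of $E$.
\end{lemma}

\begin{proof}
Take $g$ from Lemma \ref{gfun} a), and set $a=\zeta\,r\chi(h(\eta))g$ and $\mathcal A=\Op(a)$. Nelson's commutator theorem, with the harmonic oscillator as comparison operator, shows that $\mathcal A$ is essentially self-adjoint on $\Sch$. The first two commutators of $H$ with $\mathcal A$ belong to $\Psi^{-\infty,0}$, and $(H-i)^{-1}\in\Psi^{-m,0}$ preserves $\Sch$. Hence $H$ is of class $C^2(\mathcal A)$.

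Modulo $S^{-\infty,-1}$, the symbol of $i[H,\mathcal A]$ is $\zeta j(\theta,\eta)$, where $j$ has compact support in $\eta$. By (\ref{bracket}), $j>0$ where $h(\eta)=E$. By compactness and ellipticity there are $C,c>0$ such that
\[
j+C\jp\xi^{-2m}(h_A-E)^2\ge3c
\]
everywhere. Thus, modulo $S^{0,-1}$, the symbol of
\[
i[H,\mathcal A]+C(H-E)\jp D^{-2m}(H-E)-2c
\]
is the square of a real element of $S^{0,0}$. This operator is therefore bounded from below by an element $K_0$ of $\Psi^{0,-1}$. If $I$ is an interval around $E$ with $C|I|^2\le c$, we obtain (\ref{mourre}) with the compact operator $K=\one_I(H)K_0\one_I(H)$.
\end{proof}

A Mourre estimate excludes singular continuous spectrum. We also need to know that the absolutely continuous spectrum misses no set of positive measure.

\begin{lemma}\label{full}
If $Z\subset\Ehyp$ is a Borel set and $\one_Z(H)P_{\rm ac}=0$, then $|Z|=0$.
\end{lemma}

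\begin{proof}
Remove from $Z$ the eigenvalues of $H$. By Lemma \ref{hyp} and (B), we then have $\one_Z(H)=0$. Suppose that $|Z|>0$, and let $E\in Z$ be a point of density. With $\mathcal A$ as in Lemma \ref{hyp}, the estimate (\ref{mourre}) holds near $E$ with $K=0$.

This estimate and the $C^2$ bounds are unchanged if $\mathcal A$ is replaced by $\mathcal A-y$, $y\in\R$. We may therefore apply (B) to the direct sum of the pairs $(H,\mathcal A-y)$, $y\in\mathbb Q$. By Stone's formula and continuity in $y$, there is a neighbourhood $I$ of $E$ such that
\[
\|\one_\Delta(H)\jp{\mathcal A-y}^{-1}\|^2\le C|\Delta|,\qquad\Delta\subset I,\quad y\in\R .
\]
For a unit vector $v$, define a measure by
\[
\omega_v(\Delta)=\int_\R\|\one_\Delta(H)\jp{\mathcal A-y}^{-2}v\|^2\,dy=\frac\pi2\int_\R e^{-2|\tau|}\,\|\one_\Delta(H)e^{i\tau\mathcal A}v\|^2\,d\tau ;
\]
the two expressions are equal by Plancherel's theorem. Let $I_\epsilon=[E-\epsilon,E+\epsilon]\subset I$. Since $\int\|\jp{\mathcal A-y}^{-1}v\|^2dy=\pi$, the first expression gives
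\[
\omega_v(I_\epsilon)=\omega_v(I_\epsilon\setminus Z)\le\pi C|I_\epsilon\setminus Z|=o(\epsilon),
\]
uniformly in $v$.

On the other hand, $E\in\sigma(H)$ by Lemma \ref{basic}, so we can choose $v$ with $\|(H-E)v\|\le\epsilon/4$. Let $C_1=\|[H,\mathcal A]\|$. For $|\tau|\le\epsilon/4C_1$ we have $\|(H-E)e^{i\tau\mathcal A}v\|\le\epsilon/2$, and hence $\|\one_{I_\epsilon}(H)e^{i\tau\mathcal A}v\|^2\ge3/4$. The second expression then gives $\omega_v(I_\epsilon)\ge c\epsilon$, with $c>0$ independent of $\epsilon$. This is a contradiction for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Point a) follows from Lemma \ref{hyp} and (B), because $\jp{\mathcal A}^s\jp x^{-s}$ is bounded for $0\le s\le1$. Point b) follows from Lemma \ref{dio} and Proposition \ref{decay}.

Let $\mathcal G=\Edio\setminus\mathcal N$. By Proposition \ref{meas} b), the set $\mathcal N'=\mathcal I\setminus(\Ehyp\cup\mathcal G)$ is null. By Proposition \ref{loc} a), $\one_{\mathcal G}(H)=0$. So the absolutely continuous spectrum in $\mathcal I$ is carried by $\Ehyp$, which differs from $\{E\mid\rho(E)\in\mathbb Q\}$ by a null set. Together with Lemma \ref{full}, this proves c).

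By Lemma \ref{aver}, $\one_{\mathcal N'}(H_t)=0$ for almost every $t$. Point d) then follows from Proposition \ref{loc} b) and c).
\end{proof}

For radial symbols, the interval $\mathcal I$ is the whole interior of the essential spectrum.

\begin{theorem}\label{gen}
Let $h$ be radial, and let $\mathcal C$ be the closure of $\Edio$.
\begin{itemize}
\item[a)] For every profile $b$, the set $\mathcal C$ is compact, has positive measure and has no isolated point, and $\one_{\mathcal C}(H)P_{\rm ac}=0$.
\item[b)] If $b$ belongs to the dense $G_\delta$ set $\mathcal B$, then $\Ehyp$ is dense in $[h(0),\infty)$ and has infinitely many components. The set $\mathcal C$ is a Cantor set, the eigenvalues of $H$ are nowhere dense, and
\[
\sigma_{\rm ac}(H)=[h(0),\infty).
\]
\end{itemize}
\end{theorem}

\begin{proof}
a) The set $\mathcal C$ is bounded, since $\rho=1$ for $k>\max b$. It is disjoint from the open set $\Ehyp$, so $\one_{\mathcal C}(H)P_{\rm ac}=0$ by Theorem \ref{crit} c). The set $\Edio$ is non-empty. By Proposition \ref{meas} a) and c), every open interval that meets it does so in a set of positive measure. This proves the other assertions.

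b) Let $J\subset\mathcal I$ be an open interval. If $\rho$ is constant on $J$, its value is rational by Proposition \ref{meas} a). Otherwise $J$ contains the whole level set of some rational in $(0,1)$, which has positive length by Proposition \ref{tongues}. In both cases $J$ meets $\Ehyp$, by Proposition \ref{meas} b). So $\Ehyp$ is dense, and $\mathcal C$ is nowhere dense. The function $\rho$ is constant on each component of $\Ehyp$ and takes every rational value in $(0,1)$ on $\Ehyp$, so there are infinitely many components. The statements on the eigenvalues and on $\sigma_{\rm ac}(H)$ follow from Theorem \ref{crit} a) and c).
\end{proof}

\noindent
{\it Example 1. The field of Miller and Simon.} Let $h(\xi)=|\xi|^2$, and let $b$ be constant. The equation $\varphi'=(k/b)\sin\varphi-1$ is then autonomous. For $k<b$ it has no equilibrium, and
\[
\rho(E)=1-\sqrt{1-E/b^2},\qquad0<E<b^2 .
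\]
For $k>b$ it has two hyperbolic equilibria, and $\rho=1$. Theorem \ref{crit} gives the essential support $[b^2,\infty)$, in agreement with \cite{MS}, and shows that it is unchanged by non-radial perturbations of $B$ in $S^{-3}$ and of $V$ in $S^{-2}$. By Theorem \ref{gen}, on the other hand, there are profiles arbitrarily close to the constant one for which every subinterval of $[0,b^2]$ contains absolutely continuous spectrum.

\medskip\noindent
{\it Example 2. The relativistic Hamiltonians.} The symbol $h(\xi)=\jp\xi$ is radial, so Theorems \ref{crit} and \ref{gen} apply to $\Op^A(\jp\xi)$. The quantization entered only through Lemma \ref{symb}, so they also apply to $\Op(\jp{\xi-A(x)})$. The results for $\Pi^2$ carry over to $(\Pi^2+1)^{1/2}$ by the functional calculus. The three operators compared in \cite[Section 6]{IMP} thus have the same essential support of the absolutely continuous spectrum, since (\ref{oderad}) does not involve $h_0$.

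\begin{remark}
Three questions are left open. For a fixed operator we do not exclude singular continuous spectrum on the exceptional null set of energies; we do so only for almost every coupling constant. We do not treat profiles $b$ with zeros. We also do not know whether every non-constant positive profile opens a tongue with rotation number in $(0,1)$.
\end{remark}

\end{document}
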